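\documentclass[reqno]{amsart}

\usepackage{hyperref}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tK}{\widetilde{K}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Th}{Th}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[Families of nearby Lagrangians]{Families of nearby Lagrangians and the unstable Gauss map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The strong form of the nearby Lagrangian conjecture predicts that the space of closed exact Lagrangians in the cotangent bundle of a closed manifold is contractible. A counterexample was found recently for a certain product of two spheres.

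We prove that the strong form fails for \emph{every} closed manifold of dimension six and for \emph{every} closed manifold of sufficiently large dimension. In fact each path component of the space of exact Lagrangians has non-zero homotopy groups in infinitely many degrees. The families we construct are smoothly trivial, and they are detected by the Gauss map before stabilization.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $M$ be a closed connected manifold of dimension $n$, and let $\Lag(M)$ be the space of closed exact Lagrangian submanifolds of $T^*M$ with the $C^\infty$ topology. Arnold's nearby Lagrangian conjecture says that $\Lag(M)$ is connected. Its strong form says that $\Lag(M)$ is contractible. Abouzaid \cite{Ab} and Kragh \cite{Kr1} proved that every $L\in\Lag(M)$ projects to $M$ by a homotopy equivalence; a short proof of a large part of this is in \cite{Kr2}. Further constraints were found in \cite{AK,ACGK}, and for families in \cite{CP}. The strong form holds for $S^2$ \cite{HPW}, and so does its local version for Lagrangian planes in $\R^4$ \cite{EP}. Connectedness is also known for the torus \cite{DGI} and the Klein bottle \cite{GWY}. On the other hand, it was shown in \cite{OAI} that $\Lag(S^9\times S^{N-1})$ is disconnected for some large $N$. That construction uses tubes and generating functions, as suggested in \cite{AIS}, and it depends on the product structure of the base.

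It is natural to ask whether the strong form survives for some class of manifolds of high dimension, for instance the aspherical ones. We show that it survives for none. For a prime $p$ we write $P^k=S^{k-1}\cup_pD^k$ for the Moore space and $\pi_k(-;\Z/p)=[P^k,-]$.

\begin{theorem}\label{thm:1}
There is an integer $n_0$ such that the following holds when $n=6$ and when $n\geq n_0$. If $M$ is any closed connected $n$-manifold, then no path component of $\Lag(M)$ is contractible. More precisely, there is a prime $p$, depending only on $n$, such that for every $L\in\Lag(M)$
\[
\pi_k(\Lag(M),L;\Z/p)\neq 0\qquad\text{for infinitely many }k.
\]
These classes are represented by families that are null-homotopic as families of smooth submanifolds. When $n=6$ we can take $p=7$, and if $M$ is orientable we can take $k=22,34,46,\dots$
\end{theorem}

\begin{remark}
The same conclusion holds for stably parallelizable manifolds of dimension $7,8,9$ or $10$, see Remark~\ref{rem:par}. The method does not produce new path components of $\Lag(M)$. It gives nothing in dimensions $3,4,5$, and we do not treat general $M$ with $6<n<n_0$.
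\end{remark}

The construction has three steps. The first starts from Milnor's example of a vector bundle over $P^8$, for $p=7$, which is trivial as a topological bundle but not stably trivial as a vector bundle \cite[Lemma 9.1]{Mi}. Together with smoothing theory and the Adams map it gives families of compactly supported diffeomorphisms of $\R^n$ whose derivative $\beta$ is non-zero in mod $p$ K-theory.

In the second step we lift these diffeomorphisms to $T^*\R^n$ and cut them off. This gives symplectomorphisms supported in a thin neighborhood of the isotropic sphere $S^{n-1}\subset T^*_0\R^n$. This sphere is subcritical, so Gromov's h-principle lets us move it in a family whose framing is twisted by a class $a\in\pi_*U(n)$. Conjugating by this family produces symplectomorphisms whose derivative is the Samelson product $\langle a,\beta\rangle$.

In the third step we apply these symplectomorphisms to small pieces of $L$ and study the Gauss map of the resulting family. A Samelson product vanishes in the stable unitary group, so the Gauss map is stably trivial. The main difficulty is that the topology of $L$ could make it trivial unstably as well. Indeed, the Pontryagin classes of $L$ contribute Samelson products of their own, and when $L$ is not orientable the top cell is invisible at odd primes. We overcome the first problem by using a class $\beta$ which comes from a degree larger than $n$, where $L$ has no characteristic classes. We overcome the second by letting the place where $L$ is modified run through a cycle in $L$.

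Several of these ideas have earlier sources. Cotangent lifts of families of diffeomorphisms were used to build families of symplectomorphisms by Dimitroglou Rizell and Evans \cite{DE}. Casals, Keating and Smith \cite{CKS} combined loops of contactomorphisms with a cut-off and with the Milnor--Munkres pairing, of which the second step is a variant. Moore spaces were used to study diffeomorphisms of discs in \cite{CS}, and the derivative map is the subject of \cite{CSS}. The K-theory calculation is a relative form of Bott's calculation of Samelson products \cite{Bo}, in the spirit of \cite{HK}.

The paper is organized as follows. Section~\ref{sec:diff} constructs the diffeomorphisms and Section~\ref{sec:symp} the symplectomorphisms. Section~\ref{sec:obs} sets up the obstruction in K-theory. In Section~\ref{sec:lag} we define the families of Lagrangians and give a numerical criterion for them to be essential. Section~\ref{sec:proof} deduces Theorem~\ref{thm:1}.

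\section{Diffeomorphisms of discs and their derivatives}\label{sec:diff}

From now on $p$ is a prime with $p\equiv7 \bmod 8$, and
\[
j=(p+1)/2 .
\]
Maps and homotopies between pointed spaces are pointed. The group $\tK(P^k)$ vanishes for odd $k$. For even $k$ it is $\Z/p$, generated by a class pulled back from the top cell $S^k$. We call $(n,p)$ \emph{admissible} if
\[
n\geq p-1\qquad\text{or}\qquad 16\leq n<p\leq 5n/4 .
\]

Write $\Diff_c(\R^n)$ for the group of compactly supported diffeomorphisms and $\Theta_k$ for the group of homotopy $k$-spheres. We use the following results.
\begin{itemize}
\item For $n\geq5$ there is Morlet's equivalence $\Diff_c(\R^n)\simeq\Omega^{n+1}(PL_n/O_n)$. Under it the derivative $\Diff_c(\R^n)\to\Omega^nO(n)$ is induced by $PL_n/O_n\to BO(n)$, and the Gromoll map $\pi_k\Diff_c(\R^n)\to\pi_{k-1}\Diff_c(\R^{n+1})$ is induced by stabilization. Moreover $\pi_0\Diff_c(\R^n)\cong\pi_{n+1}(PL/O)\cong\Theta_{n+1}$. See \cite{BL,Ce} and the accounts in \cite{CS,CSS}.
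\item The order of $\Theta_{4k-1}$ is divisible by $2^{2k-1}-1$ for $k\geq2$ \cite{KM}.
\item Let $C(D^n)$ be the space of smooth concordances. The map from $\pi_kC(D^n)$ to $\pi_k$ of the stable concordance space is an isomorphism if $n\geq\max(2k+9,3k+7)$ \cite{Ig}. The stable concordance space is a homotopy functor \cite{Ha}.
\item For $k\geq3$ there is a map $P^{k+2p-2}\to P^k$ inducing an isomorphism in K-theory \cite{Ad,CN}.
\end{itemize}

\begin{lemma}\label{lem:order}
If $(n,p)$ is admissible, then $\pi_p(PL_n/O_n)$ contains an element of order $p$ with non-zero image in $\pi_p(PL/O)$.
\end{lemma}

\begin{proof}
Since $2$ is a square modulo $p$, the prime $p$ divides $2^{(p-1)/2}-1$. Hence $\Theta_p$ contains an element of order $p$. This proves the lemma for $n=p-1$, and by stabilization for $n\geq p-1$.

Now let $16\leq n<p-1$ and $p\leq5n/4$. For $n\leq h\leq p-2$ put $k=p-1-h$. The fibration $\Diff_\partial(D^{h+1})\to C(D^h)\to\Diff_\partial(D^h)$ gives an exact sequence
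\[
\pi_kC(D^h)\to\pi_k\Diff_c(\R^h)\to\pi_{k-1}\Diff_c(\R^{h+1})\to\pi_{k-1}C(D^h)
\]
whose middle map is the Gromoll map. Conjugation by the reflection in the first coordinate acts on this sequence. Since $k\leq n/4-1$ and $n\geq16$, the two outer groups are stable. The reflection is homotopic to the identity as a self-map of $D^h$, so it acts trivially on them. After inverting $2$ the Gromoll map is therefore an isomorphism on $(-1)$-eigenspaces.

The reflection acts by $-1$ on $\pi_0\Diff_c(\R^{p-1})=\Theta_p$. So the $(-1)$-eigenspace of $\pi_{p-1-n}\Diff_c(\R^n)[\frac12]$ maps isomorphically onto $\Theta_p[\frac12]$, and the lemma follows.
\end{proof}

Fix an admissible pair. For an integer $m\geq1$ put
\[
r=p+1+2(p-1)m,\qquad d=r-n-2,
\]
and take $m$ so large that $d\geq3$. Let $G(n)$ be the monoid of homotopy equivalences of $S^{n-1}$.

\begin{proposition}\label{prop:diff}
There is a map $f\colon P^d\to\Omega\Diff_c(\R^n)$ whose derivative
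\[
\beta\colon S^{n+1}\wedge P^d=P^{r-1}\to O(n)
\]
has the following properties.
\begin{enumerate}
\item It becomes null-homotopic in $G(n)$.
\item The class $b\in\tK(P^r)$ of the complexification of the bundle clutched by $\beta$ is a generator, and it is pulled back from $\tK(S^{2j})$ by a map $P^r\to S^{2j}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Extend the element of Lemma~\ref{lem:order} to a map $P^{p+1}\to PL_n/O_n$. We claim that the composite to $BO$ is essential. If not, the composite to $PL/O$ lifts to $PL$, and the bottom cell gives an element of order $p$ in $\pi_p(PL)=\pi_{p+1}(BPL)$. But the stable stems contain no $p$-torsion in positive degrees below $2p-3$, so $p$-locally $\pi_{p+1}(BPL)\cong\pi_{p+1}(G/PL)\cong\Z$. This proves the claim. Since $p+1\equiv0\bmod 8$, complexification is an isomorphism $\widetilde{KO}(P^{p+1})\to\tK(P^{p+1})$. So the complexified class generates $\tK(P^{p+1})$, and it is pulled back from $S^{p+1}=S^{2j}$.

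Precompose with an $m$-fold composite of Adams maps to get $P^r\to PL_n/O_n$. Its adjoint is a map $f\colon P^d\to\Omega^{n+2}(PL_n/O_n)\simeq\Omega\Diff_c(\R^n)$, and (2) holds. The map $P^r\to BO(n)$ is null-homotopic in $BPL_n$. Since $O(n)\to G(n)$ factors through the action of $PL_n$ on $\R^n-\{0\}$, we get (1).
\end{proof}

\section{Twisting the framing of an isotropic sphere}\label{sec:symp}

We write points of $\C^n=T^*\R^n$ as $(x,y)$, and we freely use the deformation retraction of $Sp(2n,\R)$ onto $U(n)$. Let $i$ be an \emph{odd} integer with $n/2<i<n$, and let
\[
a\in\pi_{2i-1}U(n)\cong\tK(S^{2i})\cong\Z
\]
be twice a generator. Put
\[
Z=S^{2i-n}\wedge P^d,\qquad N=S^{2i-1}\wedge P^{r-1}.
\]
The Samelson product $\langle a,\beta\rangle\colon N\to U(n)$ is the pointwise commutator of $a$ and $\beta$.

\begin{proposition}\label{prop:symp}
There is a map $\Psi\colon Z\to\Symp_c(\C^n)$, null-homotopic in $\Diff_c(\C^n)$, whose derivative $S^{2n}\wedge Z\to U(n)$ is homotopic to $\langle a,\beta\rangle$ precomposed with a homotopy equivalence $S^{2n}\wedge Z\simeq N$.
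\end{proposition}

Let $\Sigma=\{x=0,\ |y|=1\}$. This is an isotropic sphere of dimension $n-1$. We identify $U=\{y\neq0\}$ with $\Sigma\times\R^{n+1}$ using $\theta=y/|y|$ and $(x,\rho)=(x,\log|y|)$. In the next lemma $\beta$ is regarded as a family of compactly supported maps $\beta_\zeta\colon\R^{n+1}\to O(n)\subset U(n)$, for $\zeta\in P^d$.

\begin{lemma}\label{lem:cut}
For any neighborhood $U_0\subset U$ of $\Sigma$ there is a map $\varphi\colon P^d\to\Symp_c(U_0)$ such that the family of maps
\[
(\theta\circ\varphi_\zeta,\ D\varphi_\zeta)\colon U\to\Sigma\times Sp(2n,\R)
\]
is homotopic, with compact support in $U$, to the family $(\theta,\ \beta_\zeta(x,\rho))$.
\end{lemma}

\begin{proof}
We may assume that the loops $f_{\zeta,\tau}$, $\tau\in[0,1]$, of Proposition~\ref{prop:diff} are smooth in $\tau$ and supported in the unit ball. We suppress $\zeta$. The cotangent lifts
\[
F_\tau(x,y)=\big(f_\tau(x),\ Df_\tau(x)^{-T}y\big)
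\]
are generated by a Hamiltonian that is linear in $y$ and vanishes for $|x|\geq1$. Multiply it by a function of $|y|$ that is $0$ for $|y|\leq1$ and $1$ for $|y|\geq2$, and let $\Phi_\tau$ be the resulting flow. It is the identity where $|y|\leq1$ or $|x|\geq1$. For a large constant $C$ it equals $F_\tau$ where $|y|\geq C$. Since $F_1$ is the identity, $\varphi=\Phi_1$ has compact support in $U$.

For fixed $x$ and $\theta$ consider the map
\[
[1,C]\times[0,1]\to\Sigma\times Sp(2n,\R),\qquad (R,\tau)\mapsto(\theta\circ\Phi_\tau,\ D\Phi_\tau)(x,R\theta).
\]
It has the constant value $(\theta,I)$ on the sides $R=1$ and $\tau=0$, and at the corner $(C,1)$. It therefore gives a homotopy between the loops on the two other sides. One of these is $(\theta\circ\varphi,D\varphi)$ along a ray, and the other is $\tau\mapsto(\theta\circ F_\tau,DF_\tau)(x,C\theta)$.

The matrix $DF_\tau$ is block triangular with diagonal blocks $Df_\tau$ and $Df_\tau^{-T}$. Scale the off-diagonal block to zero and retract $GL(n,\R)$ onto $O(n)$. This shows that $(\theta\circ\varphi,D\varphi)$ is homotopic with compact support to $(\beta(x,\rho)\theta,\ \beta(x,\rho))$. By Proposition~\ref{prop:diff}(1) the first component can then be deformed to $\theta$.

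It remains to shrink the support. View $U$ as the cotangent bundle of $\{y\neq0\}\subset\R^n$. Conjugate $\varphi$ by the cotangent lift of $(\theta,\rho)\mapsto(\theta,\epsilon\rho)$, and then by the conformally symplectic map $(x,y)\mapsto(\delta x,y)$. As $\epsilon$ and $\delta$ decrease from $1$ this is a homotopy in $\Symp_c(U)$. For small $\epsilon$, and then small $\delta$, the supports lie in $U_0$.
\end{proof}

We represent $a$ by a map $\Sigma\wedge S^{2i-n}\to U(n)$, and write it as a family $\alpha_s\colon\Sigma\to U(n)$ for $s\in S^{2i-n}$.

\begin{lemma}\label{lem:emb}
There are a tubular neighborhood $U_0$ of $\Sigma$ and a family of symplectic embeddings $\iota_s\colon U_0\to\C^n$, $s\in S^{2i-n}$, equal to the inclusion at the base point, such that
\begin{enumerate}
\item the family is null-homotopic through smooth embeddings, and
\item the family $D\iota_s\colon U_0\to Sp(2n,\R)$ is homotopic to $\alpha_s\circ\theta$.
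\end{enumerate}
\end{lemma}

\begin{proof}
A formal isotropic embedding is an embedding together with a homotopy, through injective bundle maps, from its differential to an isotropic bundle map. For a manifold of dimension less than $n$, the inclusion of the isotropic embeddings into $\C^n$ in the formal ones is a weak homotopy equivalence. This is Gromov's h-principle for subcritical isotropic embeddings \cite{Gr}, \cite[\S12.4]{EM}.

We have $2i-1\equiv1\bmod4$ and $2i-1\leq2n-3$. So $\pi_{2i-1}O(2n)$ is stable and has order at most $2$, and $a$ is null-homotopic in $GL(2n,\R)$. Choose paths $\alpha_{s,\tau}$ from $I$ to $\alpha_s$ accordingly. Their restrictions to $T\Sigma$ make the inclusion of $\Sigma$ into a family of formal isotropic embeddings.

The h-principle gives isotopies $e_{s,\tau}$ from the inclusion to isotropic embeddings. It also gives a deformation of the paths $\alpha_{s,\tau}|T\Sigma$ into the paths $De_{s,\tau}$, which is constant at $\tau=0$ and isotropic at $\tau=1$. Restriction of linear isomorphisms to a subspace is a fibration, and so is restriction of symplectic isomorphisms to an isotropic subspace. So we can lift the deformation and obtain maps $\alpha'_{s,\tau}\colon\Sigma\to GL(2n,\R)$ extending $De_{s,\tau}$. Here $\alpha'_{s,0}=I$, and the family $\alpha'_{s,1}$ is symplectic and homotopic to $\alpha_s$ through symplectic matrices.

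By the tubular neighborhood theorem, $e_{s,\tau}$ extends to an isotopy of a neighborhood of $\Sigma$ with derivative $\alpha'_{s,\tau}$ along $\Sigma$. By Moser's argument, the embeddings at $\tau=1$ are isotopic near $\Sigma$ to symplectic ones with the same $1$-jet along $\Sigma$. All of this can be kept constant over the base point. By compactness one neighborhood $U_0$ serves for all parameters.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:symp}]
Take $U_0$ and $\iota$ from Lemma~\ref{lem:emb}, and $\varphi$ from Lemma~\ref{lem:cut}. Put
\[
\Psi_{s,\zeta}=(\iota_s\varphi_\zeta\iota_s^{-1})\circ\varphi_\zeta^{-1},
\]
where both factors are extended by the identity. This is the identity if $s$ or $\zeta$ is the base point. By Lemma~\ref{lem:emb}(1) it is null-homotopic in $\Diff_c(\C^n)$.

The derivative of $\iota_s\varphi_\zeta\iota_s^{-1}$ at $\iota_s(\xi)$ is
\[
D\iota_s(\varphi_\zeta(\xi))\cdot D\varphi_\zeta(\xi)\cdot D\iota_s(\xi)^{-1},
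\]
which is a compactly supported function of $\xi\in U_0$. Using the smooth isotopy of Lemma~\ref{lem:emb}(1), we move this value from the point $\iota_s(\xi)$ to the point $\xi$. By Lemma~\ref{lem:emb}(2) the result is homotopic to $\alpha_s(\theta\circ\varphi_\zeta)\cdot D\varphi_\zeta\cdot\alpha_s(\theta)^{-1}$. By Lemma~\ref{lem:cut} this is homotopic to $\alpha_s(\theta)\beta_\zeta\alpha_s(\theta)^{-1}$.

Every compactly supported self-map of $\C^n$ is linearly homotopic to the identity. So the derivative of a composite is homotopic to the pointwise product of the derivatives, and
\[
D\Psi_{s,\zeta}\simeq\alpha_s(\theta)\,\beta_\zeta(x,\rho)\,\alpha_s(\theta)^{-1}\beta_\zeta(x,\rho)^{-1}
\]
on $U$, extended by $I$. When $s$ is the base point, the homotopies used for the two factors of $\Psi$ coincide and cancel. Thus the whole homotopy is pointed on $Z$. The right hand side is $\langle a,\beta\rangle$ composed with the collapse map $S^{2n}\to\Sigma\wedge S^{n+1}$, which has degree $\pm1$.
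\end{proof}

\section{An obstruction in K-theory}\label{sec:obs}

We use Grothendieck's operations $\gamma_t=\sum_k\gamma^kt^k$. For a vector bundle $V$ we write $\gamma_t(V)$ for their value on $V-\operatorname{rank}V$. The operations $\gamma^k$, $k\geq1$, are additive on suspensions. For $\xi\in\tK(S^{2h})$ we have
\begin{equation}\label{eq:sphere}
\gamma^k(\xi)=(-1)^{k-1}(k-1)!\,S(h,k)\,\xi .
\end{equation}
Here $S(h,k)$ is a Stirling number of the second kind, so $S(h,h)=1$ and $S(h,k)=0$ for $k>h$. This follows from $\lambda^k\xi=(-1)^{k-1}k^{h-1}\xi$.

\begin{lemma}\label{lem:split}
Let $n\leq2p-4$ and $k\geq n+4$. Let $Y$ be a finite pointed complex whose cells, apart from the base point, have dimensions in $[h,h+n]$. Then $Y\wedge P^k$ is homotopy equivalent to a wedge of Moore spaces $P^{k'}$ with $h+k\leq k'\leq h+k+n$.

On any finite wedge of Moore spaces which is a suspension, $\tK$ is killed by $p$, and $\gamma^l=0$ on $\tK$ for all $l>p$.
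\end{lemma}

\begin{proof}
The space $Y\wedge P^k$ is in the stable range, so we may work with the spectrum $Y\wedge S/p$. The map $S/p\to H\F_p$ is $(2p-3)$-connected. Hence the Hurewicz map
\[
\pi_*(Y\wedge S/p)\to H_*(Y\wedge S/p;\Z)=\widetilde H_*(Y;\F_p)
\]
is onto. Lift a homogeneous basis. As $p$ is odd the lifts are killed by $p$, so they extend to maps from Moore spectra. The wedge of these maps is a homology isomorphism, and this proves the first statement.

On a wedge of Moore spaces every class is a sum of classes pulled back from even spheres, and it is killed by $p$. The second statement now follows from \eqref{eq:sphere}, since $p$ divides $(l-1)!$ for $l>p$.
\end{proof}

The restriction $K(BU)\to K(BU(n))$ is onto, and $K^{-1}(BU(n))=0$. So $K(BU,BU(n))$ is the kernel of this restriction, and for $k>n$ the class $\gamma^k$ has a unique lift to $K(BU,BU(n))$.

Let $(X,X_0)$ be a finite CW pair, and let $V\to X$ be a Hermitian bundle of rank $n$. Define
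\[
\G=\pi_2\big(\Map(X,BU),\ \Map(X,BU(n))\big).
\]
Here all maps agree on $X_0$ with a fixed classifying map of $V$, which is also the base point. An element of $\G$ is an automorphism of $V$, equal to the identity over $X_0$, together with a stable null-homotopy of it. The homotopy sequence of the pair reads
\begin{equation}\label{eq:exact}
K^{-2}(X,X_0)\to\G\xrightarrow{\ \partial\ }\pi_0\Aut(V\text{ rel }X_0).
\end{equation}
An element $g\in\G$ is also a map of pairs
\[
(X\times D^2,\ X\times S^1\cup X_0\times D^2)\to(BU,BU(n)),
\]
and we put
\[
\Gamma(g)=\sum_{k>n}g^*(\gamma^k)\,t^k\ \in\ K^{-2}(X,X_0)[[t]].
\]
This is natural in $(X,X_0,V)$. It is a homomorphism, because the group operation of $\G$ is concatenation in the disc.

\begin{lemma}\label{lem:kernel}
If $\partial g$ is trivial, then there is a class $c\in K^{-2}(X,X_0)$ such that
\[
\Gamma(g)-\gamma_t(V)\big(\gamma_t(c)-1\big)
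\]
is a polynomial of degree at most $n$.
\end{lemma}

\begin{proof}
By \eqref{eq:exact}, $g$ is the Whitney sum of $V$ and a class $c$. It therefore factors through the pair $(BU\times BU,\ BU(n)\times *)$. The K-theory of this pair injects into $K(BU\times BU)$, so the usual sum formula for $\gamma^k$ holds in it for $k>n$. The term $\gamma^k(V)$ vanishes as a relative class, since the classifying map of $V$ lands in $BU(n)$. This leaves $g^*\gamma^k=\sum_{l\geq1}\gamma^{k-l}(V)\gamma^l(c)$.
\end{proof}

We now take $(X,X_0)=(N,*)$ and $V$ trivial. Then $K^{-2}(N,*)=\tK(S^{2i}\wedge P^r)\cong\Z/p$. Since $p$ is odd, this group is generated by the external product $ab$.

\begin{lemma}\label{lem:samelson}
There are elements $g_\pm\in\G$ with $\partial g_\pm=\langle\pm a,\beta\rangle$ and $\Gamma(g_-)=-\Gamma(g_+)$. If $i+j>n$ and $i\leq p$, then the coefficient of $t^{i+j}$ in $\Gamma(g_+)$ is non-zero.
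\end{lemma}

\begin{proof}
The classes $\pm a$ and $\beta$ define a bundle of rank $n$ on $S^{2i}\vee P^r$. Their Whitney sum extends it stably over the product. This gives a map of pairs
\[
(S^{2i}\times P^r,\ S^{2i}\vee P^r)\to(BU,BU(n)).
\]
The product is the mapping cone of the generalized Whitehead product $N\wedge S^1\to S^{2i}\vee P^r$, whose composite with the map to $BU(n)$ is adjoint to the Samelson product up to a universal sign \cite{Ar}. Restricting to the cone, and reversing the orientation of the disc if necessary, gives $g_\pm$.

The K-theory of this pair injects into that of the product. So, up to the same universal sign, $\Gamma(g_\pm)$ is the part of degree greater than $n$ in
\[
\big(\gamma_t(\pm a)-1\big)\big(\gamma_t(b)-1\big).
\]
The first factor changes sign with $a$. By Proposition~\ref{prop:diff}(2) and \eqref{eq:sphere} the two factors have degrees at most $i$ and $j$, and the coefficient of $t^{i+j}$ in their product is $\pm(i-1)!\,(j-1)!\,ab$. This is non-zero because $i,j\leq p$.
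\end{proof}

\section{Families of Lagrangians and their Gauss maps}\label{sec:lag}

Fix $L\in\Lag(M)$. The inclusion $L\subset T^*M$ is a homotopy equivalence \cite{Ab,Kr1}; in particular $L$ is connected. Choose a Riemannian metric on $L$, and let $V=TL\otimes\C\cong T(T^*M)|_L$. In this section we assume that $(n,p)$ is admissible and that $n\leq2p-4$. The space $Z$ is a Moore space $P^D$ with
\[
D=2i+r-2n-2,
\]
and we take $m$ so large that $D\geq n+4$.

We first choose where to modify $L$. Let $\F_p^{\,o}$ be the orientation local system of $L$ with fiber $\F_p$. Let $l\leq n$ be the least integer with $H_l(L;\F_p^{\,o})\neq0$; it exists because $L$ has a twisted fundamental class. Let $Q\to L$ be the bundle of unitary frames of $V$. Its Serre spectral sequence has $E^2$-term $H_*(L;\F_p^{\,o})\otimes H_*(U(n);\F_p)$, which vanishes in base degrees below $l$. Hence $H_l(Q;\F_p^{\,o})\to H_l(L;\F_p^{\,o})$ is onto. Let $T$ be the $l$-skeleton of $Q$. Then
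\begin{equation}\label{eq:onto}
H_l(T;\F_p^{\,o})\to H_l(L;\F_p^{\,o})\neq0\quad\text{is onto.}
\end{equation}
When $L$ is orientable we have $l=0$, and we take $T$ to be a point. We write points of $T$ as pairs $(v,u)$, with $v\in L$ and $u\colon\C^n\to V_v$ unitary. Let $E\to T$ be the pull back of $TL$. Our parameter space is
\[
W=\Th(E)\wedge Z .
\]
By Lemma~\ref{lem:split} it is a wedge of Moore spaces of dimensions between $D+n$ and $D+2n$.

Identify a neighborhood of $L$ with a neighborhood of the zero section in $T^*L$. The cotangent lifts of the exponential maps give Darboux charts $\psi_v$, defined near $0$ in $V_v=T_vL\oplus T_vL$, in which $L$ is the first summand. After conjugating by a dilation, we may assume that $\Psi$ and its smooth null-homotopy are supported in the open ball of radius $\epsilon$, where $\epsilon$ is much smaller than these charts. For $(v,u)\in T$, $y\in T_vL$ and $z\in Z$ define an embedding $\ell\colon L\to T^*M$ by
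\[
\ell(\exp_vx)=\psi_v\big(u\Psi_zu^{-1}(x,y)-(0,y)\big)\qquad\text{for }|x|\leq\epsilon,
\]
and by the inclusion elsewhere. It is Lagrangian. It is exact, since it differs from the inclusion only on a ball. It equals the inclusion when $|y|\geq\epsilon$ or $z$ is the base point. So the images define a pointed map
\[
\Lambda\colon W\to\Lag(M).
\]
Applying the same formula to the smooth null-homotopy of $\Psi$ shows that $\Lambda$ is null-homotopic as a family of smooth submanifolds.

\begin{proposition}\label{prop:main}
Let $e\geq0$ be such that the coefficients of $t^k$ in $\gamma_t(V)^{-1}$ vanish in $K(L)/p$ for all $k>e$. If
\[
i\leq p\qquad\text{and}\qquad i+j>\max(p,\ n+e),
\]
then $\Lambda$ is not null-homotopic.
\end{proposition}

The proof needs some notation and two lemmas. Let $D(E)$ and $S(E)$ be the disc and sphere bundles of radius $\epsilon$, and put
\[
X=L\times D(E)\times Z,\qquad X_0=L\times\big(S(E)\times Z\cup D(E)\times *\big).
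\]
Then $X/X_0=L_+\wedge W$. We also write $V$ and $TL$ for their pull backs to $X$. Let $X'\subset X$ consist of the points $(\exp_vx,(v,u,y),z)$ with $|x|\leq\epsilon$. Over $X'$ the chart $\psi_v$ identifies $V$ with $V_v$, and $TL$ with $T_vL$. So $V|_{X'}$ is trivialized by $u$, and also by the complex conjugate frame $\bar u$. Sending such a point to $(u^{-1}(x,y),z)$, and the rest of $X$ to the base point, defines a map
\[
\kappa\colon X/X_0\to S^{2n}\wedge Z\simeq N .
\]
The last equivalence is the one in Proposition~\ref{prop:symp}.

\begin{lemma}\label{lem:kappa}
The space $X/X_0$ is a wedge of Moore spaces, and $\kappa$ has a homotopy section.
\end{lemma}

\begin{proof}
The first statement follows by applying Lemma~\ref{lem:split} to $L_+$ and each summand of $W$.

The map $\kappa$ is the smash product of the identity of $Z$ with a map $L_+\wedge\Th(E)\to S^{2n}$. The latter pulls back the generator of $H^{2n}(S^{2n};\F_p)$ to the Thom class of the graph of $T\to L$. Slant product with this class is the composite
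\[
\widetilde H_{n+l}(\Th(E);\F_p)\cong H_l(T;\F_p^{\,o})\to H_l(L;\F_p^{\,o})\cong H^{n-l}(L;\F_p),
\]
where the last map is Poincar\'e duality. This is non-zero by \eqref{eq:onto}. Hence $\kappa$ is onto in integral homology. Since $N$ is a Moore space, some wedge summand of $X/X_0$ maps to $N$ by a homotopy equivalence.
\end{proof}

Let $A$ be the automorphism of $V$ that equals $u\,(\langle a,\beta\rangle\circ\kappa)\,u^{-1}$ over $X'$ and the identity elsewhere. Let $\bar A$ be its conjugate with respect to the real structure of $V=TL\otimes\C$.

\begin{lemma}\label{lem:gauss}
If $\Lambda$ is null-homotopic, then $A\bar A^{-1}$ is homotopic to the identity relative to $X_0$.
\end{lemma}

\begin{proof}
Since $L\subset T^*M$ is a homotopy equivalence, $TL$ extends to a Lagrangian distribution $H$ on $T^*M$. The space of embeddings of $L$ is a fiber bundle over the space of their images. So a null-homotopy of $\Lambda$ lifts to a homotopy $\ell_\tau$ of Lagrangian embeddings, constant over the base point, such that $\ell_0=\ell$ and $\ell_1$ is a family of parametrizations of $L$.

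Over $X\times[0,1]$, the bundle $\ell_\tau^*T(T^*M)$ together with its subbundle $\ell_\tau^*H$ is isomorphic to the pull back of its restriction to $\tau=0$. The tangent subbundle $D\ell_\tau(TL)$ equals $\ell_\tau^*H$ at $\tau=1$. Therefore $D\ell(TL)$ is homotopic to $\ell^*H$, relative to $X_0$, as a Lagrangian subbundle of $\ell^*T(T^*M)$.

The linear homotopy in the charts from $\ell$ to the inclusion identifies the pair $(\ell^*T(T^*M),\ell^*H)$ with $(V,TL)$. In each chart $H$ agrees along $L$ with the constant distribution $T_vL$, and the chart retracts linearly onto $L$. So up to homotopy this identification is given by the constant trivialization of the chart. It takes $D\ell(TL)$ to the subbundle that equals
\[
u\,D\Psi_z(u^{-1}(x,y))\,u^{-1}(TL)
\]
over $X'$ and $TL$ elsewhere. By Proposition~\ref{prop:symp} this is homotopic to $A(TL)$. We conclude that $A(TL)$ is homotopic to $TL$ relative to $X_0$.

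A Lagrangian subbundle $\lambda\subset V$ determines the antilinear involution $c_\lambda$ that fixes it. The unitary automorphism $c_\lambda c_{TL}$ is the identity for $\lambda=TL$, and it is $A\bar A^{-1}$ for $\lambda=A(TL)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Complex conjugation fixes $\beta$. It acts on $\pi_{2i-1}U(n)$ by $(-1)^i=-1$. So $\bar A$ is homotopic to the automorphism given by $\bar u\,(\langle-a,\beta\rangle\circ\kappa)\,\bar u^{-1}$ over $X'$ and by the identity elsewhere.

Pull back the element $g_+$ of Lemma~\ref{lem:samelson} by $\kappa$ using the trivialization $u$, and pull back $g_-$ using $\bar u$. Extend both trivially outside $X'$. We obtain elements $g_1,g_2$ of the group $\G$ of $(X,X_0,V)$, with $\partial g_1=A$ and $\partial g_2=\bar A$. For $g=g_1g_2^{-1}$, naturality and excision give
\[
\Gamma(g)=2\kappa^*\Gamma(g_+).
\]
By Lemmas~\ref{lem:samelson} and~\ref{lem:kappa}, the coefficient of $t^{i+j}$ in $\Gamma(g)$ is non-zero. All its coefficients are supported on $X'$, where $V$ is trivial. Hence $\gamma_t(V)^{-1}\Gamma(g)=\Gamma(g)$.

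Suppose that $\Lambda$ is null-homotopic. By Lemma~\ref{lem:gauss}, $\partial g$ is trivial. By Lemma~\ref{lem:kernel} there is a class $c\in K^{-2}(X,X_0)$ such that $\Gamma(g)-\gamma_t(V)(\gamma_t(c)-1)$ has degree at most $n$. The group $K^{-2}(X,X_0)$ is killed by $p$, by Lemmas~\ref{lem:split} and~\ref{lem:kappa}. Multiplying by $\gamma_t(V)^{-1}$, we find that
\[
\Gamma(g)-\big(\gamma_t(c)-1\big)
\]
is a polynomial of degree at most $n+e$. Since $i+j>n+e$, the coefficient of $t^{i+j}$ in $\Gamma(g)$ equals $\gamma^{i+j}(c)$. Since $i+j>p$, this is zero by Lemma~\ref{lem:split}. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:proof}

Let $L\in\Lag(M)$. It is enough to find $p$, $i$ and $e$, depending only on $n$, that satisfy the assumptions of Section~\ref{sec:lag} and of Proposition~\ref{prop:main}. Indeed, for every large $m$ the map $\Lambda\colon W\to\Lag(M)$ is then essential, so it is essential on some wedge summand of $W$. This gives a non-zero and smoothly trivial class in $\pi_k(\Lag(M),L;\Z/p)$ for some $k\in[D+n,D+2n]$, and $D$ tends to infinity with $m$.

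The coefficient of $t^k$ in $\gamma_t(V)^{-1}=\gamma_t(-V)$ restricts to zero on the $(2k-1)$-skeleton of $L$. In particular it vanishes when $2k>n$, so we may always take $e=\lfloor n/2\rfloor$.

We first consider large $n$. By the prime number theorem for arithmetic progressions there is an $n_0\geq16$ such that for all $n\geq n_0$ the interval $[n+4,5n/4]$ contains a prime $p\equiv7\bmod8$. The pair $(n,p)$ is admissible, and $n\leq2p-4$. Let $i$ be whichever of $n-1$ and $n-2$ is odd, and let $e=\lfloor n/2\rfloor$. Then $n/2<i<n$ and $i\leq p$, and
\[
i+j\geq n-2+\frac{n+5}{2}>\frac{3n}{2}\geq\max(p,\ n+e).
\]
This proves the theorem for $n\geq n_0$.

Now let $n=6$. Take $p=7$, so that $j=4$, and take $i=5$. The pair $(6,7)$ is admissible and $6\leq2p-4$. The class $\gamma^3(-V)$ lies in the top stage of the skeleton filtration of $K(L)$, where it is represented by $\pm c_3(-V)$. This class is killed by $2$, because $V$ is the complexification of a real bundle. So we may take $e=2$, and then
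\[
i+j=9>8=\max(p,\ n+e).
\]
Here $d=12m$ and $D=12m+4$, so every $m\geq1$ is allowed. If $M$ is orientable then so is $L$. In that case $T$ is a point and $W=P^{12m+10}$. This gives the degrees $22,34,46,\dots$ and completes the proof. \qed

\begin{remark}\label{rem:par}
If $M$ is stably parallelizable then $V$ is stably trivial, and we may take $e=0$. With $p=7$, Proposition~\ref{prop:main} then applies to $n=7,8$ using $i=5$, and to $n=9,10$ using $i=7$.
\end{remark}

\end{document}
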